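\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Exotic $K3$ surfaces and cyclic groups of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many symplectic exotic $K3$ surfaces on which every finite group that acts smoothly is cyclic of odd order. They have no smooth involution, and no nontrivial finite-order automorphism of a $K3$ surface is smoothable on them. We also construct, for every odd $n$, exotic $K3$ surfaces with a symplectic $\Z_n$-action that is trivial on homology. This answers a question of Edmonds.
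\end{abstract}
\maketitle

\section{Introduction}

A \emph{homotopy $K3$ surface} is a smooth manifold homeomorphic to a $K3$ surface, oriented to have signature $-16$. All group actions on it are assumed effective.

\subsection*{Restrictions on symmetry}
Chen and Kwasik \cite{CK1} found infinitely many symplectic homotopy $K3$ surfaces $X_\alpha$ with the following properties.
\begin{itemize}
\item A diffeomorphism of odd prime order $p$ acts trivially on a maximal positive subspace of $H^2$, and on all of $H^2$ if $p>7$.
\item Holomorphic automorphisms of prime order $\ge7$ are not smoothable on $X_\alpha$. Neither are anti-holomorphic involutions that fix a surface of genus $\ge2$.
\item A finite group $G$ cannot act smoothly if $[G,G]$ contains $(\Z_2)^4$, or contains a copy of $Q_8$ whose elements of order $4$ are conjugate in $G$.
\end{itemize}
To our knowledge, these are the strongest restrictions on smooth finite symmetry previously known for any homotopy $K3$ surface. See \cite{CK2} for symplectic actions of large groups. These results exclude no group of prime order. Chen and Kwasik asked whether some exotic $K3$ surface has no symplectic $\Z_p$-action for some $p\le19$ \cite[\S3]{Ch}. Our first theorem answers this, even for smooth actions, and excludes all noncyclic groups.

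\begin{mainthm}\label{A}
There are infinitely many pairwise non-diffeomorphic symplectic homotopy $K3$ surfaces $X$ with the following properties.
\begin{enumerate}
\item Every finite group that acts smoothly on $X$ is cyclic of odd order. In particular, $X$ has no smooth involution.
\item A diffeomorphism $g$ of prime order $p$ acts trivially on a maximal positive subspace of $H^2(X;\R)$, and $\chi(\Fix g)>24/(p+1)$.
\item No nontrivial finite-order automorphism of a complex $K3$ surface is topologically conjugate to a diffeomorphism of $X$.
\end{enumerate}
\end{mainthm}

\subsection*{Homologically trivial actions}
A finite group that acts smoothly on a homotopy $K3$ surface, and trivially on its homology, has odd order by Matumoto \cite{Ma} and Ruberman \cite{Ru}. By McCooey it is abelian \cite{Mc1} and contains no $\Z_p\times\Z_p$ \cite{Mc2}. It is trivial if it preserves a symplectic form with trivial canonical class \cite{CK0}. Edmonds asked whether any nontrivial example exists, and posed the problem of showing that there is none of odd prime order \cite[Question 14, Problem 16]{E2}. In fact examples of every odd order exist.

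\begin{mainthm}\label{B}
For every odd $n\ge3$, infinitely many symplectic homotopy $K3$ surfaces carry a symplectic $\Z_n$-action that is trivial on integral homology. The fixed set consists of four $(-2)$-spheres and sixteen points.
\end{mainthm}

With the results just quoted, this gives a classification.

\begin{maincor}
A finite group acts smoothly and homologically trivially on some homotopy $K3$ surface if and only if it is cyclic of odd order.
\end{maincor}

For large $n$, Theorem \ref{B} also answers Question (1) of \cite{CK2}: a finite group that acts holomorphically on no $K3$ surface can act symplectically on a homotopy $K3$ surface. For $n=3$ it contradicts the nonexistence assertion of \cite{Ki}. The construction, in Section \ref{secB}, is explicit and independent of the other sections.

We do not decide whether the manifolds of Theorem \ref{A} have any nontrivial cyclic symmetry. Nor do we decide whether the \emph{standard} $K3$ surface has a homologically trivial periodic diffeomorphism.

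\subsection*{Method}
From \cite{CK1} we take the idea of making the basic classes span an isotropic lattice $L$ with $L^\perp/L=2(-E_8)$. Fang's mod $p$ vanishing theorem was applied to the spin structure in \cite{CK1,LN}. We apply it to every residue class of $L/pL$. We then compare the resulting constraints at the fixed points with the Tate cohomology of $L^\perp/L$.

\section{The manifolds of Theorem \ref{A}}

Write $H=H^2(X;\Z)=H_2(X;\Z)$. For $a\in H$, let $\SW(2a)$ be the Seiberg--Witten invariant of the spin structure twisted by a line bundle with first Chern class $a$.

Call a homotopy $K3$ surface $X$ \emph{admissible} if it has Seiberg--Witten simple type and $H$ contains a primitive isotropic sublattice $L$, with basis $T_1,T_2,T_3$, such that:
\begin{itemize}
\item[(R1)] $M:=L^\perp/L\cong 2(-E_8)$;
\item[(R2)] $\SW(2\sum a_iT_i)=\pm1$ whenever all $|a_i|\le24$;
\item[(R3)] every diffeomorphism of $X$ fixes $L$ pointwise.
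\end{itemize}
We will prove (1)--(3) of Theorem \ref{A} for every admissible $X$.

\begin{proposition}\label{exist}
There are infinitely many admissible symplectic homotopy $K3$ surfaces.
\end{proposition}

\begin{proof}
The Kummer surface is the resolution of $(S^1\times T^3)/\pm1$. It splits as $A_-\cup(T^3\times I)\cup A_+$. Each $A_\pm$ is the resolution of $(T^3\times[-\epsilon,\epsilon])/\pm1$ and is simply connected. The three coordinate $2$-tori $T_1,T_2,T_3$ of $T^3$ span a primitive isotropic lattice $L$ satisfying (R1) \cite[Lemmas 2.1, 4.2]{CK1}. Let $T_4$ be a linear torus in the class $T_1+T_2+T_3$. Put the four tori at different levels of $T^3\times I$. They are symplectic for the form of \cite[Lemma 2.1]{CK1}.

Choose integers $24\le r_1<r_2<r_3$ and $r_4>2r_3$. For $i\le3$ let $K_i$ be the $(2,2r_i+1)$ torus knot, and let $K_4$ be the $(r_4,1)$-cable of the trefoil. These knots are fibered, with Alexander polynomials
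\[
\Delta_i(t)=\pm\sum_{|j|\le r_i}(-t)^j\quad(i\le3),\qquad \Delta_4(t)=t^{r_4}-1+t^{-r_4}.
\]
Let $X$ be the result of knot surgery along each $T_i$ with the knot $K_i$.

We use the following theorem \cite{FS1,FS2}. In a simply connected $4$-manifold with $b^+>1$, knot surgery along a square-zero torus $T$ with simply connected complement preserves the homeomorphism type and multiplies the Seiberg--Witten series by $\Delta(e^{2T})$. The result is symplectic if $T$ is symplectic and the knot is fibered.

We check the hypothesis on complements at each step. The complement of a level torus $T$ in a collar $T^3\times I$ is $T\times P$, with $P$ a pair of pants. Attach the surgered collar to a simply connected manifold with boundary $T^3$. This kills $\pi_1T$ and one boundary loop of $P$. It therefore kills the meridian of the knot, hence the knot group, hence a second boundary loop of $P$. So the union is simply connected. By induction, the pieces on both sides of the next collar are simply connected. By van Kampen's theorem, so is the complement of the next torus.

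Thus $X$ is a symplectic homotopy $K3$ surface with Seiberg--Witten series $\prod_i\Delta_i(e^{2T_i})$. It has simple type. Since $r_4>2r_3$, the three terms of $\Delta_4$ contribute disjoint sets of monomials, and (R2) follows.

The convex hull of $\{a:\SW(2a)\ne0\}$ is the zonotope $\sum_i[-r_i,r_i]T_i$. Its edge vectors are $\pm2r_iT_i$, and their divisibilities are distinct. So the $r_i$ are diffeomorphism invariants, and every diffeomorphism sends $T_i$ to $\pm T_i$. The relation $T_4=T_1+T_2+T_3$ forces the four signs to agree.

The space $L\otimes\R$ projects isomorphically to every maximal positive subspace of $H\otimes\R$. A diffeomorphism acting by $-1$ on $L$ would therefore reverse the homology orientation and give $\SW(-c)=-\SW(c)$. This contradicts the symmetry of the series, and proves (R3).
\end{proof}

\section{Diffeomorphisms of prime order}\label{secprime}

Until Section \ref{secB}, $X$ is admissible. Let $g$ be a periodic diffeomorphism. An invariant complement of $L\otimes\R$ in $L^\perp\otimes\R$ is negative definite and isomorphic to $M\otimes\R$. Its orthogonal complement has signature $(3,3)$, and $g$ acts trivially on it by (R3). So $g$ fixes a maximal positive subspace pointwise. With the Lefschetz formula we get
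\begin{equation}\label{lef}
\chi(\Fix g)=8+\tr(g|M),\qquad \Sign(g)=-\tr(g|M).
\end{equation}

Now let $g$ have prime order $p$. Put $C=\langle g\rangle$, $F=\Fix g$ and $\zeta=e^{2\pi i/p}$. Write $\hH^i(\cdot)$ for the Tate cohomology of $C$, and $h^i$ for its dimension over $\F_p$.

If $p$ is odd, $g$ preserves each $E_8$ summand of $M$. By \cite[Lemma 4.5]{CK1}, the pair $(\tr,h^1)$ on such a summand is $(8,0)$ or is in the following list:
\begin{equation}\label{table}
\begin{array}{ll}
p=3:&(5,0),\ (2,0),\ (-1,2),\ (-4,4);\\
p=5:&(3,0),\ (-2,2);\\
p=7:&(1,0).
\end{array}
\end{equation}

\subsection{Index formulas}
For odd $p$, the set $F$ consists of points and orientable surfaces, and $g$ has a unique lift of order $p$ to the spin bundle. For $p=2$, Bryan \cite{Bry} shows that an involution with $b^+(X/C)=3$ has exactly eight fixed points and lifts to an involution of the spin bundle.

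An isolated fixed point has \emph{type} $(\alpha,\beta)$ if $g$ acts there by $\operatorname{diag}(\zeta^\alpha,\zeta^\beta)$ in oriented complex coordinates. Call it \emph{standard} if $\beta\equiv-\alpha$. Two points of types $(\alpha,\beta)$ and $(\alpha,-\beta)$ form a \emph{cancelling pair}. The $G$-signature theorem \cite{AS} says
\begin{equation}\label{sig}
\Sign(g)=-\sum_x\cot\frac{\pi\alpha_x}{p}\cot\frac{\pi\beta_x}{p}+\sum_Y Y^2\csc^2\frac{\pi\alpha_Y}{p}.
\end{equation}
Here $x$ runs over isolated fixed points, $Y$ runs over fixed surfaces, and $\alpha_Y$ is the normal rotation number.

Let $\mathcal L$ be an equivariant line bundle with $c_1=a\in L$. Its \emph{weight} $w_x\in\F_p$ at a fixed point is defined by $g|\mathcal L_x=\zeta^{w_x}$. The index of the Dirac operator twisted by $\mathcal L$ is a virtual representation of dimension $2$. Let $d_j$ be the multiplicity of the eigenvalue $\zeta^j$ in it. By \cite{AB,AS},
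\begin{equation}\label{dirac}
\sum_jd_j\zeta^j=\sum_x\zeta^{w_x}\nu_x(g)+\sum_Y(\text{a linear combination of $Y^2$ and $a\cdot Y$}).
\end{equation}
For odd $p$, with exponents taken in $\F_p$,
\[
\nu_x(g)=(\zeta^{\alpha_x/2}-\zeta^{-\alpha_x/2})^{-1}(\zeta^{\beta_x/2}-\zeta^{-\beta_x/2})^{-1}.
\]

For $p=2$ we have $\nu_x=\pm\frac14$. When $\mathcal L$ is trivial, the quaternionic structure makes $d_0$ and $d_1$ even, so $\sum\nu_x=d_0-d_1\equiv2\pmod4$. Hence the eight signs agree, and we choose the lift that makes them positive. For every $p$, a standard point then has $\nu_x(g)=|1-\zeta^{\alpha_x}|^{-2}$.

We use two results from gauge theory. They apply because $b^+(X/C)=b^+(X)=3$.
\begin{itemize}
\item[(V)] If $d_j\le1$ for all $j$, then $\SW(2a)\equiv0\pmod p$. This is the vanishing theorem of Fang and Nakamura \cite{Fa,Na}; see also \cite{Ba}.
\item[(O)] If $\mathcal L$ is equivariantly trivial, then $d_0\le2$. This is the orbifold $10/8$ inequality \cite{FF}.
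\end{itemize}

\subsection{Fixed surfaces}
For odd $p$, put $e=\sum_YY^2$.

\begin{lemma}\label{orth}
Every fixed surface $Y$ lies in $L^\perp$. So $Y^2$ is even and nonpositive, and $Y^2=0$ only if $[Y]\in L$.
\end{lemma}

\begin{proof}
By Smith theory, the Betti numbers of $F$ sum to at most $24$. Over $1\le j<p$, the averages of $\cot^2(\pi j/p)$ and $\csc^2(\pi j/p)$ are $(p-2)/3$ and $(p+1)/3$. Average \eqref{sig} over the generators of $C$ and apply Cauchy--Schwarz. This gives $-16\le8(p-2)+(p+1)e/3$, so $e>-24$.

For a manifold of simple type, the adjunction inequality
\[
|c\cdot\Sigma|+\Sigma^2\le2\operatorname{genus}(\Sigma)-2
\]
holds for all basic classes $c$ and all surfaces $\Sigma$ of positive genus \cite{KM,OS}. Adding a trivial handle to $Y$ gives $|c\cdot Y|+Y^2\le b_1(Y)$. Take $c=48T_i$ and sum over $Y$. We get $48\sum_Y|T_i\cdot Y|\le b_1(F)-e<48$. So $Y\in L^\perp$, and the rest follows from (R1).
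\end{proof}

\begin{lemma}\label{three}
If $p=3$, then $\chi(F)=6+3d-\frac32e$ for an integer $d\ge0$.
\end{lemma}

\begin{proof}
Take $\mathcal L$ trivial. The quaternionic structure gives $d_1=d_2=:d$, so $d_0=2-2d$, and (O) gives $d\ge0$. Let $N$ be the number of points of type $(1,-1)$ minus the number of type $(1,1)$. The surface term in \eqref{dirac} is $-Y^2/6$; compare \cite[Lemma 3.8]{CK1}. So \eqref{dirac}, \eqref{lef} and \eqref{sig} give
\[
2-3d=\frac N3-\frac e6,\qquad 8-\chi(F)=\frac N3+\frac{4e}3 .
\]
Subtract one equation from the other.
\end{proof}

Together with \eqref{lef} and \eqref{table}, this shows
\begin{equation}\label{weak}
\chi(F)\ge6\ \ (p=3),\qquad\chi(F)\ge4\ \ (p=5),\qquad\chi(F)\ge10\ \ (p\ge7).
\end{equation}
In particular, $F$ is never empty.

\subsection{Tate cohomology}\label{tate}
We recall the method of Edmonds \cite{E1}; see \cite[Chapters VI, VII]{Bro} for background. Restriction gives an isomorphism $\hH_C^*(X)\cong\hH_C^*(F)$. The spectral sequence with $E_2$-term $\hH^*(H^*(X))$ degenerates, because restriction to a fixed point splits off the bottom row and push-forward from that point splits off the top row. Hence $h^1(H)=b_1(F)$. Also the space
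\[
V=\hH^2_C(F)=\bigl(H^0(F)\otimes\hH^2(\Z)\bigr)\oplus H^2(F;\F_p)
\]
has a filtration with successive quotients
\begin{equation}\label{filt}
\hH^2(\Z)\cong\F_p,\qquad\hH^0(H),\qquad\hH^{-2}(\Z)\cong\F_p.
\end{equation}
The filtration is preserved by diffeomorphisms normalizing $C$. For a diffeomorphism that commutes with $g$ and fixes a point of $F$, it splits equivariantly.

Every invariant class in $H$ is the first Chern class of an equivariant line bundle. The image of such a bundle in $V$ records its weights on the components of $F$ and its degrees mod $p$ on the fixed surfaces. The first term of \eqref{filt} consists of the constant weights.

\begin{lemma}\label{sphere}
A fixed sphere $Y$ has $Y^2\le-2$.
\end{lemma}

\begin{proof}
By \eqref{weak}, $F\ne Y$. The equivariant line bundle dual to $Y$ has nonzero weight on $Y$ and zero weight on the other components. So $[Y]$ is nonzero in $\hH^0(H)$, and hence in $H$. A homologically essential sphere of square zero would force $\SW=0$ \cite[\S2.4]{GS}. Now use Lemma \ref{orth}.
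\end{proof}

Let $k$ be the dimension of the kernel of $L/pL=\hH^0(L)\to\hH^0(H)$. Let $W\subset V$ be the image of the group of equivariant line bundles with $c_1\in L$. By Lemma \ref{orth}, an element of $W$ is determined by its weights.

\begin{lemma}\label{count}
We have $\dim W=4-k$ and $h^1(M)=b_1(F)+2k$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{filt}. The sequence $0\to L^\perp\to H\to L^*\to0$ gives an exact sequence
\[
0\to\hH^0(L^\perp)\to\hH^0(H)\to\hH^0(L^*)\to\hH^1(L^\perp)\to\hH^1(H)\to0 .
\]
By Tate duality, $\hH^0(H)\to\hH^0(L^*)$ is dual to $\hH^0(L)\to\hH^0(H)$, so its cokernel has dimension $k$. Thus $h^1(L^\perp)=b_1(F)+k$.

The sequence $0\to L\to L^\perp\to M\to0$ gives, by periodicity,
\[
0\to\hH^1(L^\perp)\to\hH^1(M)\to\hH^0(L)\to\hH^0(L^\perp).
\]
The last map has kernel of dimension $k$, because $\hH^0(L^\perp)$ injects into $\hH^0(H)$.
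\end{proof}

\section{Involutions, and the bound on the Euler characteristic}

\begin{lemma}\label{key}
Let $p\le5$. Suppose $F$ consists of a set $F_0$ of $24/(p+1)$ standard points, at most one further cancelling pair, and surfaces of square zero. If $w\in W$ has equal weights on the pair (when there is one), then $w$ is constant on $F_0$.
\end{lemma}

\begin{proof}
Represent $w$ by a bundle $\mathcal L$ with $c_1=a$. Tensoring with the $p$-th power of an equivariant line bundle does not change the weights. So by (R2) we may assume $\SW(2a)=\pm1$. The surfaces and the pair contribute nothing to \eqref{dirac}. Hence
\[
pd_j=2+\sum_{x\in F_0}\sum_{i=1}^{p-1}\frac{\zeta^{i(w_x-j)}}{|1-\zeta^{i\alpha_x}|^2}\le2+\frac{24}{p+1}\cdot\frac{p^2-1}{12}=2p .
\]
Equality holds only if $w_x=j$ for all $x\in F_0$. By (V), some $d_j$ is at least $2$, so equality holds for that $j$.
\end{proof}

\begin{proposition}\label{noinv}
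$X$ has no smooth involution.
\end{proposition}

\begin{proof}
Suppose $p=2$. Lemma \ref{key} gives $\dim W=1$. By Lemma \ref{count}, $k=3$ and $h^1(M)=6$.

By \eqref{lef}, $g$ has trace $0$ on $M$, so $P=\ker(1+g)\subset M$ has rank $8$. Since $M$ is unimodular, the orthogonal projection $\frac12(1-g)$ maps $M$ onto $P^*$. Thus $\hH^1(M)\cong P/2P^*$ has order $2^8/|\det P|$. It follows that $|\det P|=4$.

If $g$ exchanged the two $E_8$ summands, $|\det P|$ would be $2^8$. So $g$ preserves them and $P=P_1\oplus P_2$. If one $P_i$ were unimodular, it would have rank $0$ or $8$, being even. Then $P$ would be a whole $E_8$ summand, which is impossible. So $|\det P_1|=2$.

Choose $x$ in the first summand whose projection $x_-=\frac12(x-gx)$ generates $P_1^*/P_1$. The discriminant form is nondegenerate, so $x_-^2=\frac12(x^2-x\cdot gx)$ is not an integer. Therefore $x\cdot gx$ is odd.

Now lift $x$ to $L^\perp$ and represent it by a generic surface $\Sigma$ missing the eight fixed points. The involution acts freely on the finite set $\Sigma\cap g\Sigma$, so $x\cdot gx$ is even, as observed in \cite{E1}. This is a contradiction.
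\end{proof}

\begin{remark}
This proof uses only (R1), that $g$ fixes $L$, and that each class of $L/2L$ contains an $a$ with $\SW(2a)$ odd. So it applies to the manifolds $X(d_1,d_2,d_3)$ of \cite{CK1} when all $d_i$ are odd. Diffeomorphisms of those manifolds act diagonally on $L$. Hence any finite group acting smoothly on one of them has a commutator subgroup of odd order.
\end{remark}

\begin{proposition}\label{strict}
If $g$ has odd prime order $p$, then $\chi(F)>24/(p+1)$.
\end{proposition}

\begin{proof}
By \eqref{weak}, we must exclude $(p,\chi(F))=(3,6)$ and $(5,4)$. In both cases \eqref{lef} and \eqref{table} give $h^1(M)=4$, so
\begin{equation}\label{four}
b_1(F)+2k=4 .
\end{equation}
All fixed surfaces have square zero. For $p=3$ this follows from Lemma \ref{three}, and for $p=5$ it follows from $M^g=0$. So none is a sphere.

Let $c$ be the number of fixed surfaces, and put $\delta=\sum_Y(\operatorname{genus}Y-1)$. By \eqref{four}, $\delta$ is $0$ or $1$. There are $24/(p+1)+2\delta$ isolated points. We claim they form $24/(p+1)$ standard points and $\delta$ cancelling pairs.

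For $p=3$, the proof of Lemma \ref{three} gives $N=6$, which is the claim. For $p=5$, the terms of \eqref{sig} sum to $4$. Their possible values are
\[
1\pm\tfrac2{\sqrt5}\ \text{ for type }(\alpha,-\alpha),\qquad
-1\pm\tfrac2{\sqrt5}\ \text{ for }(\alpha,\alpha),\qquad
\pm\tfrac1{\sqrt5}\ \text{ for }(\alpha,\pm2\alpha).
\]
Points with opposite values form a cancelling pair. If there are four points, the rational parts show that all are standard. If there are six, the rational parts leave two cases.
\begin{itemize}
\item Five points are standard and one has type $(\alpha,\alpha)$. If the last cancelled none of the others, all six irrational parts would have the same sign, which is impossible.
\item Four points are standard and two have type $(\alpha,\pm2\alpha)$. The irrational parts of the first four sum to a multiple of $4/\sqrt5$, so the last two cancel.
\end{itemize}
This proves the claim.

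By Lemma \ref{count} and \eqref{four}, $\dim W=2+c+\delta$. So the space $W'$ of restrictions of elements of $W$ to the isolated points has dimension at least $2+\delta$. If $\delta=0$, this contradicts Lemma \ref{key}.

Suppose $\delta=1$. Let $\{x,y\}$ be the pair and $u$ its indicator function. By Lemma \ref{key}, the subspace $\{w\in W':w_x=w_y\}$ lies in the span of $1$ and $u$. Since $\dim W'\ge3$, we get $u\in W'$, and some $w\in W'$ has $w_x\ne w_y$.

Take the difference of the Dirac indices for $w+u$ and $w$. It is a virtual representation of dimension $0$, so its character at $g$ is divisible by $1-\zeta$ in $\Z[\zeta]$. By \eqref{dirac}, this character value is $(\zeta-1)(\zeta^{w_x}-\zeta^{w_y})\nu_x(g)$. That is a unit of $\Z[\zeta]$, a contradiction.
\end{proof}

Proposition \ref{strict}, the list \eqref{table} and Lemma \ref{count} give the following bound.

\begin{lemma}\label{genus}
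We have $b_1(F)\le4$. Moreover $b_1(F)\le2$, unless $p=3$ and $g$ fixes no nonzero vector in one of the two $E_8$ summands.
\end{lemma}

\section{No action of $\Z_p\times\Z_p$}

\begin{proposition}\label{rank}
The group $A=\Z_p\times\Z_p$ does not act smoothly on $X$.
\end{proposition}

\begin{proof}
Suppose it does. Then $p$ is odd. Let $C$ run over the $p+1$ subgroups of order $p$, with fixed sets $F_C$, and put $\chi_C=\chi(F_C)$. Call the two-dimensional components of the $F_C$ \emph{singular surfaces}.

At a point of $X^A$, the tangent representation is a sum of two characters with different kernels. So $X^A$ is finite, and each of its points is a transverse intersection of exactly two singular surfaces. Distinct singular surfaces meet nowhere else. Put $n=|X^A|$ and $n_Y=|Y\cap X^A|$. Then $\sum_Yn_Y=2n$.

If $n_Y>0$, then $A$ acts on $Y$ through a group of order $p$. In that case $n_Y\ge2$, and the Riemann--Hurwitz formula reads
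\begin{equation}\label{RH}
b_1(Y)=p\,b_1(Y/A)+(p-1)(n_Y-2).
\end{equation}

Let $\rho$ be the rank of $M^A$. Let $m_C$ be the common multiplicity in $M\otimes\C$ of the characters with kernel $C$, and put $m=\sum_Cm_C$. Then
\[
16=\rho+(p-1)m,\qquad\chi_C=24-p(m-m_C).
\]
Since $\chi_C\equiv n\pmod p$, the number
\[
f=m-\frac{24-n}{p}=m_C-\frac{\chi_C-n}{p}
\]
is an integer. It satisfies
\begin{equation}\label{fid}
p(p-1)f=(p-1)n-p\rho-8(p-3).
\end{equation}
For $p=3$ we also have
\begin{equation}\label{sumchi}
\sum_C\chi_C=96-9m=24+\tfrac92\rho .
\end{equation}

\emph{Step 1: a lower bound for $f$.} Let $\tau_C\ge0$ be the sum of $n_Y-2$ over the surfaces $Y\subset F_C$ with $n_Y>0$. Let $F'$ be the union of the components of $F_C$ that are not $A$-invariant, and put $\varphi=(b_0(F')+b_2(F'))/p$. Then $\chi(F')\le p\varphi$.

An invariant surface has $\chi(Y)-n_Y\le p(2-n_Y)$ if $n_Y>0$. It has $\chi(Y)\le0$ if $n_Y=0$, since $A/C$ then acts freely on it. Therefore $\chi_C-n\le p(\varphi-\tau_C)$, that is,
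\[
f\ge m_C-\varphi+\tau_C.
\]

Take $h\in A\setminus C$, and let $V$ be the space of Section \ref{tate} for $C$. The components of $F'$ give $\varphi$ free $\F_p[A/C]$-summands of $V$. So $h-1$ has rank at least $(p-1)\varphi$ on $V$. On $\hH^0(C;H)$, which is a quotient of $H^C/pH^C$, it has rank at most $(p-1)m_C$. By \eqref{filt} the two ranks differ by at most $2$. They are equal if $n>0$, because the filtration then splits equivariantly.

Suppose $n=0$. Then $p$ divides $24$, so $p=3$. We get $m_C\ge\varphi-1$, so $f\ge-1$ and $m\ge7$. By \eqref{sumchi}, $\sum\chi_C\le33$. Each $\chi_C$ is a multiple of $3$, so some $\chi_C\le6$. This contradicts Proposition \ref{strict}. Hence $n>0$ and $m_C\ge\varphi$, and so
\begin{equation}\label{fbound}
f\ge\tau_C\ge0\qquad\text{for every }C.
\end{equation}

\emph{Step 2: cycles of spheres.} Suppose $g\in A$ preserves a sphere $S$, with rotation numbers $x$ and $-x$ at two fixed points and normal rotation numbers $y$ and $y'$ there. The degree of the equivariant normal bundle satisfies
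\begin{equation}\label{rot}
y-y'\equiv xS^2\pmod p.
\end{equation}

Consider a cycle $S_0,S_1,\dots,S_\ell=S_0$ of singular $(-2)$-spheres, and let $g\ne1$ fix $S_0$ pointwise. Orient the spheres successively so that consecutive intersections are positive. Let $x_i$ be the rotation number of $g$ on $S_i$ at the point joining it to $S_{i-1}$. Then \eqref{rot} gives $x_{i-1}+x_{i+1}=2x_i$. So $x_i=ix_1$, with $x_1\ne0$. Thus $p$ divides $\ell$, and $g$ fixes $S_i$ pointwise exactly when $p$ divides $i$.

\emph{Step 3: the case $p\ge5$.} By Lemma \ref{genus} and \eqref{RH}, every surface with $n_Y>0$ is a sphere with $n_Y=2$. These spheres form disjoint cycles of total length $n$. On one cycle,
\[
-\Bigl(\sum y_iS_i\Bigr)^2=\sum(y_{i-1}\pm y_i)^2+\sum(-S_i^2-2)y_i^2 .
\]
By Lemma \ref{sphere}, this form has nullity at most one, and it is definite unless all $S_i^2=-2$. In that case the cycle has length at least $p$, by Step 2.

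The spheres define classes in $M^A$, so $\rho\ge n(1-1/p)$. Now \eqref{fid} gives $f<0$, contradicting \eqref{fbound}.

\emph{Step 4: the singular surfaces when $p=3$.} Let $d_C\ge0$ be the integer of Lemma \ref{three} for $C$. Summing that lemma over $C$ and using \eqref{sumchi} gives $3\rho=2\sum d_C-\sum_YY^2$. By \eqref{fid}, $6f=2n-3\rho$. Hence
\begin{equation}\label{master}
6f+2\sum_Cd_C=\sum_Y(n_Y+Y^2),
\end{equation}
where $Y$ runs over all singular surfaces. We claim:
\begin{itemize}
\item[$(*)$] All $d_C$ vanish, and every singular surface either has square zero or is a $(-2)$-sphere with $n_Y=2$.
\end{itemize}

If $n_Y>0$, then Lemma \ref{genus} and \eqref{RH} give $n_Y=\operatorname{genus}(Y)+2\le4$. Call $Y$ \emph{exceptional} if $n_Y>0$ and $Y^2=0$. Such a surface lies in $L$, so it is orthogonal to all singular surfaces and $n_Y$ is even. It is not a sphere, so it has genus $2$ and $n_Y=4$.

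A non-exceptional surface contributes at most $n_Y-2$ to \eqref{master} if $n_Y>0$, and at most $0$ if $n_Y=0$. So if there is no exceptional surface, the right side is at most $\sum\tau_C\le4f$. Then $f$, the $d_C$, the $\tau_C$ and all terms on the right vanish. This gives $(*)$.

Suppose there is an exceptional surface. Then $f\ge2$ by \eqref{fbound}, so the right side of \eqref{master} is at least $12$. Let $R_C$ be the contribution of the surfaces in $F_C$. If $F_C$ contains an exceptional surface, its other surfaces are spheres and $R_C\le4$. Otherwise $R_C\le b_1(F_C)/2\le2$.

On each $E_8$ summand some $C$ fixes a nonzero vector, since $A$ is not cyclic. So if $b_1(F_C)=4$ for all four $C$, Lemma \ref{genus} shows that neither summand has a nonzero $A$-fixed vector. Then $\rho=0$ and $\sum\chi_C=24$, contradicting Proposition \ref{strict}. Thus some $C_0$ has $b_1(F_{C_0})\le2$ and $R_{C_0}\le1$.

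The other three subgroups then have $R_C\ge3$, so each fixes an exceptional surface. The only singular surface that could have $n_Y$ odd is now a single torus in $F_{C_0}$. Since $\sum n_Y$ is even, there is no such surface, and $R_{C_0}\le0$. So both sides of \eqref{master} equal $12$. All $d_C$ and all non-exceptional terms vanish, which again gives $(*)$.

\emph{Step 5: changing the action.} A singular $(-2)$-sphere $S$ cannot meet a singular surface $Y$ of square zero. Indeed $S\cdot Y=0$, so they would meet at both points of $S\cap X^A$. Applying \eqref{rot} to a nontrivial element that fixes $Y$ would give $S^2\equiv0\pmod3$. So by $(*)$ the singular spheres form cycles as in Step 2.

Fix $C=\langle g\rangle$, and let $s$ be the number of spheres in $F_C$. By $(*)$ and Lemma \ref{three}, $\chi_C=6+3s$. Each of these spheres is followed in its cycle by two spheres $S_1,S_2$ that $g$ rotates. This gives $s$ disjoint chains.

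An invariant regular neighborhood $U$ of a chain is an equivariant plumbing, determined by the Euler numbers and the rotation numbers of Step 2. It is therefore the minimal resolution of a neighborhood of the origin in $\{xy=z^3\}$, with the action $z\mapsto\zeta^{\pm1}z$. The fixed set in $U$ is two discs and a point.

Replace $U$ by the Milnor fiber $\{xy=z^3+\epsilon\}$, with the action given by the same formula. The actions agree on the boundary. By simultaneous resolution \cite{Bri}, the identification of the boundaries extends to a (non-equivariant) diffeomorphism between the Milnor fiber and $U$. So the replacement does not change the smooth manifold $X$.

The fixed set in the Milnor fiber is an annulus, so each replacement lowers the Euler characteristic of the fixed set by $3$. After $s$ replacements we have a diffeomorphism of $X$ of order $3$ whose fixed set has Euler characteristic $6$. This contradicts Proposition \ref{strict}.
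\end{proof}

\section{Proof of Theorem \ref{A}}

Take the manifolds of Proposition \ref{exist}. Part (2) follows from the start of Section \ref{secprime} and Propositions \ref{noinv} and \ref{strict}.

For (3), pass to a power of prime order $p$. If this automorphism acts nontrivially on the holomorphic $2$-form, it fixes no maximal positive subspace pointwise. Otherwise it has exactly $24/(p+1)$ fixed points \cite{Ni}. Both cases contradict (2).

For (1), let $G$ act smoothly on $X$. By Propositions \ref{noinv} and \ref{rank}, $G$ has odd order and cyclic Sylow subgroups. So it is a semidirect product of two cyclic groups of coprime orders. Suppose it is not cyclic. Then it contains an element $g$ of prime order $q$, and an element $h$ of prime power order $\ell^r$ that acts on $\langle g\rangle$ by an automorphism $\lambda\in\F_q^\times$ of order $\ell$. Since $\ell$ is odd, $q\ge7$.

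On a component of $F=\Fix g$, the nonzero rotation numbers form a set of one or two elements of $\F_q^\times/\pm1$. Such a set is not invariant under $\lambda$. So $h$ preserves no component of $F$, and $\ell$ divides $\chi(F)$.

By \eqref{table}, $\chi(F)$ is $10$, $17$ or $24$. The first two values need $q=7$, which forces $\ell=3$. So $\chi(F)=24$, $\ell=3$, and $g$ acts trivially on $H$.

Since $h$ preserves no component of $F$, its Brauer character on the space $V$ of Section \ref{tate} is zero. The outer terms of \eqref{filt} contribute the two primitive cube roots of unity, and the middle term is $H/qH$. Hence $\tr(h|H)=1$, and \eqref{lef} gives
\[
\chi(\Fix h)=3,\qquad\Sign(h)=5 .
\]
By Proposition \ref{strict}, $r\ge2$. So $z=h^{3^{r-1}}$ has order $3$ and commutes with $g$.

Now apply \eqref{filt} to $\langle z\rangle$. The element $g$ acts trivially on the three quotients and has order prime to $3$. So it acts trivially on $H^0(\Fix z;\F_3)$ and preserves every component of $\Fix z$.

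Let $K$ be a component of $\Fix z$ that meets $\Fix h$. The nonabelian group $\langle g,h\rangle$ acts on $K$. It has no fixed point, because subgroups of odd order in $SO(4)$ are abelian. So $K$ is a surface on which $g$ acts nontrivially, and the induced group on $K$ is nonabelian of odd order.

By Lemma \ref{genus}, $K$ has genus at most $2$. A sphere has no such group, and a surface of genus $2$ has no symmetry of prime order $q\ge7$. So $K$ is a torus, and $h$ acts on it as a rotation of order $3$ with three fixed points. It follows that $\Fix h$ consists of exactly three isolated points, each with one rotation angle $\pm2\pi/3$.

Since $b_1(\Fix z)>0$, the element $z$ acts nontrivially on $M$, by Lemma \ref{count}. A primitive $27$th root of unity has degree $18>16$, so $h$ has order $9$. The $G$-signature theorem now gives
\[
5=\Sign(h)\le3\cot\frac\pi3\cot\frac\pi9<4.8 .
\]
This contradiction proves (1). \qed

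\section{Proof of Theorem \ref{B}}\label{secB}

We carry out the Kummer construction on $S^1\times N$, where $N$ is a cyclic branched cover of the $3$-torus.

\subsection{Four circles in the $3$-torus}
In $T^3=\R^3/\Z^3$, with coordinates $(x,y,z)$, take the disjoint oriented circles
\[
c_1=\{(t,0,\tfrac12)\},\quad c_2=\{(\tfrac12,t,0)\},\quad c_3=\{(0,\tfrac12,t)\},\quad c_4=\{(t,t,t)\}.
\]
Each is invariant under $\iota=-1$ and contains two of its eight fixed points. Choose thin round tubes about them, with linear coordinates $(t,w)\in\R/\Z\times D^2$ in which $\iota(t,w)=(-t,-w)$. Let $E$ be the complement of the open tubes. On the boundary of the $b$-th tube, let $\mu_b$ be the meridian and $\lambda_b$ the straight longitude $\{w=\text{const}\}$.

\begin{lemma}\label{solid}
Dehn filling $E$ along $\lambda_1,\lambda_2,\lambda_3$ gives a solid torus whose fundamental group is generated by $\mu_4$.
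\end{lemma}

\begin{proof}
We first show that surgery on $c_1,c_2,c_3\subset T^3$ along these slopes gives $S^3$. This is the familiar relation between $T^3$ and the Borromean rings.

The exterior of $c_3$ is $\Sigma\times S^1$, with $\Sigma$ a one-holed torus. In it, $c_1=\alpha\times\{\frac12\}$ and $c_2=\beta\times\{0\}$, where $\alpha$ and $\beta$ meet once. The slopes $\lambda_1,\lambda_2$ are the surface framings. So surgery on $c_1$ and $c_2$ gives a union of two pieces, each obtained from $\Sigma\times I$ by attaching $2$-handles along $\alpha$ at one end and along $\beta$ at the other. Each piece is a ball, and the two are glued along two discs. The union is a solid torus with meridian $\partial\Sigma$. This meridian meets $\lambda_3$ once, so filling along $\lambda_3$ gives $S^3$.

The cyclic permutation of $x,y,z$ permutes $c_1,c_2,c_3$ with their slopes, and its fixed set is $c_4$. It extends to an orientation-preserving diffeomorphism of this $S^3$ of order $3$ with fixed set $c_4$. By the solution of the Smith conjecture \cite{MB}, $c_4$ is unknotted.
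\end{proof}

The lemma gives a unique homomorphism $\phi:H_1(E)\to\Z$ with $\phi(\mu_4)=1$ and $\phi(\lambda_b)=0$ for $b\le3$. The torus $\{x=\frac14\}$ meets $c_1$ and $c_4$ once each and misses $c_2$ and $c_3$. So $\phi(\mu_1)=-1$, and likewise $\phi(\mu_2)=\phi(\mu_3)=-1$.

In homology, $\iota$ sends $\mu_b$ to $\mu_b$ and $\lambda_b$ to $-\lambda_b$. By uniqueness $\phi\circ\iota_*=\phi$, and therefore $\phi(\lambda_4)=0$ as well.

\subsection{The manifold and the action}
Fix an odd $n\ge3$ and put $\zeta=e^{2\pi i/n}$. Let $\widetilde E\to E$ be the cyclic cover defined by $\phi$ mod $n$. Complete it to a branched cover $N\to T^3$. Over each tube this cover is $(t,w)\mapsto(t,w^n)$, and a generator $g$ of the deck group acts by $(t,w)\mapsto(t,\zeta^{\pm1}w)$.

Since $\phi\circ\iota_*=\phi$, the map $\iota$ lifts to $N$ and its lifts commute with $g$. Since $n$ is odd, exactly one lift is an involution. Call it $\iota$ again. In each tube it is $(t,w)\mapsto(-t,-w)$, and it has eight fixed points in all.

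Put $Z=S^1\times N$, with the involution $j(s,v)=(-s,\iota v)$, where $s\in\R/\Z$. Then $Z/j$ has sixteen singular points of type $\C^2/\pm1$. We define $X_n$ by resolving them, using the complex structures described next.

On $T^4=S^1\times T^3$ take the symplectic form
\[
\omega_0=ds\wedge(dx+dy+dz)+dy\wedge dz+dz\wedge dx+dx\wedge dy .
\]
It is positive on each torus $\Theta_b=S^1\times c_b$. The $\omega_0$-orthogonal planes split the tube about $\Theta_b$ as $\Theta_b\times D^2$. Choose flat complex coordinates $(u,w)$ on this product in which $\omega_0$ is a sum of constant positive area forms.

Over this tube, the cover $Z\to T^4$ is $(u,w)\mapsto(u,w^n)$, and
\[
j(u,w)=(-u,-w),\qquad g(u,w)=(u,\zeta^{\pm1}w).
\]
The pullback of $\omega_0$ degenerates only in the disc factor, at $w=0$. Replace that summand by a rotation-invariant positive area form that is unchanged near $\partial D^2$ and constant near $0$. We obtain a symplectic form on $Z$, invariant under $g$ and $j$. It is K\"ahler in the tubes and flat near the sixteen points.

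The minimal resolution of $\C^2/\pm1$ has a $U(2)$-invariant K\"ahler form that is flat outside an arbitrarily small neighborhood of the exceptional curve. Glue it in at each singular point. This gives a symplectic manifold $X_n$ with a symplectic action of $\langle g\rangle=\Z_n$.

The $b$-th tube becomes the minimal resolution $U_b$ of $(\Theta_b\times D^2)/\pm1$. The function $w^2$ makes $U_b$ an elliptic fibration over a disc. Its central fiber has type $I_0^*$: a central $(-2)$-sphere meeting four exceptional spheres. Let $\Phi_b\in H_2(X_n)$ be the fiber class.

\begin{lemma}
$X_n$ is simply connected.
\end{lemma}

\begin{proof}
Fill $\widetilde E$ along the lifts of $\lambda_1,\lambda_2,\lambda_3$. The result is a connected finite cover of the solid torus of Lemma \ref{solid}, so it is a solid torus. Hence $\pi_1\widetilde E$ is normally generated by its four peripheral subgroups.

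The maps $\pi_1\widetilde E\to\pi_1N\to\pi_1(N/\iota)$ are onto, the second because $\iota$ has a fixed point. The image of each tube in $N/\iota$ deformation retracts to an arc. So the composite kills all peripheral subgroups, and $N/\iota$ is simply connected.

The space $Z/j$ is the union of two mapping cylinders of $N\to N/\iota$, glued along $N$. It is simply connected by van Kampen's theorem. Resolving the singular points does not change the fundamental group.
\end{proof}

\begin{lemma}
The canonical class of $X_n$ is $K=(n-1)\Phi_4$.
\end{lemma}

\begin{proof}
Choose an $\omega_0$-compatible almost complex structure $J$ on $T^4$ that is invariant under $-1$ and is the product structure in the tubes. It induces an almost complex structure on $X_n$ compatible with the symplectic form.

The structure $J$ is equivariantly homotopic to a constant one. So its canonical bundle has a nowhere-zero section invariant under $-1$. Pull this section back to $Z$ and let it descend to $X_n$. It is nowhere zero outside the $U_b$. On $U_b$ it is a nowhere-zero function times
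\[
(w^2)^{(n-1)/2}\,du\wedge dw .
\]
The form $du\wedge dw$ extends over the resolution without zeros. Hence $K=\frac{n-1}2(\Phi_1+\Phi_2+\Phi_3+\Phi_4)$.

The class $\Phi_b$ is represented by $S^1\times\tilde\lambda_b$, where $\tilde\lambda_b$ is any of the $n$ parallel lifts of $\lambda_b$. We have $\lambda_1+\lambda_2+\lambda_3=\lambda_4$ in $H_1(T^3)$. By transfer, $n(\tilde\lambda_1+\tilde\lambda_2+\tilde\lambda_3-\tilde\lambda_4)$ bounds a $2$-chain in $N$, which we may take to miss the fixed points of $\iota$. Multiplying by $S^1$ gives $n(\Phi_1+\Phi_2+\Phi_3-\Phi_4)=0$. Since $H_2(X_n)$ is torsion-free, $\Phi_1+\Phi_2+\Phi_3=\Phi_4$.
\end{proof}

\subsection{Conclusion}
Since $\chi(Z)=0$, we have $\chi(X_n)=\frac12(0-16)+2\cdot16=24$. From $0=K^2=2\chi+3\sigma$ we get $\sigma=-16$. Since $n$ is odd, $K$ is divisible by $2$, so $X_n$ is spin. By Freedman's theorem \cite{Fr}, $X_n$ is homeomorphic to a $K3$ surface.

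The group $\langle g,j\rangle$ acts freely on $S^1\times\widetilde E$, so $\Z_n$ acts freely outside the $U_b$. In $U_b$, the element $g$ rotates the base nontrivially, fixes the central sphere, and rotates each exceptional sphere nontrivially. So $\Fix g$ consists of four $(-2)$-spheres and sixteen points, and has Euler characteristic $24$.

By the Lefschetz formula, $g$ has trace $22$ on $H^2(X_n;\Z)\cong\Z^{22}$. Since $g$ has finite order, it acts as the identity.

Finally, $\Z_n\subset\Z_{mn}$ acts in the same way on $X_{mn}$ for every odd $m$. The canonical class of $X_{mn}$ is a basic class \cite{Ta}. It is divisible by $mn-1$, and it is nonzero because $\Phi_4$ has positive symplectic area. A given manifold has only finitely many basic classes, so the $X_{mn}$ represent infinitely many diffeomorphism types. \qed

\begin{remark}
The fixed data agree with the index constraints. Put $\theta=\pi/n$. Each $U_b$ contributes $4\cot\theta\cot2\theta-2\csc^2\theta=-4$ to the $G$-signature formula, for a total of $-16$. For $n=3$ the untwisted Dirac index has $(d_0,d_1,d_2)=(-2,2,2)$, so neither (V) nor (O) gives an obstruction.
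\end{remark}

\end{document}
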